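\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcounter{claimcounter}[thm]
\numberwithin{claimcounter}{thm}
\newtheorem{claim}[claimcounter]{Claim}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\fr}{fr}

\begin{document}

\title{Failure of the Stone property in $\ell_\infty$ by oscillation stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\ell_\infty$ fails the uniform Stone property, and that it
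embeds neither uniformly nor coarsely into any space $c_0(\Gamma)$. This answers
a question of Swift and of H\'ajek--Schlumprecht. More generally, $\ell_\infty$
has no such embedding into a Banach space with Corson's property (C). For weakly
compactly generated targets we obtain an oscillation stability theorem: every
uniformly continuous map on the unit ball of $\ell_\infty$ is almost constant on
an affine isometric copy of the unit ball of any given separable Banach space.
No measurability assumption and no additional set-theoretic axiom is needed. Both
proofs use vectors whose amplitude changes by small steps, after
Bice--de Rancourt--Hubi\v{c}ka--Kone\v{c}n\'y.
\end{abstract}

\maketitle

\section{Introduction}

A cover of a metric space is \textit{uniform} if, for some $r>0$, each open ball
of radius $r$ lies inside one of its members. It is \textit{point-finite} if no
point belongs to infinitely many members. A metric space has the \textit{uniform
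Stone property} if each of its uniform covers is refined by a point-finite
uniform cover. The name comes from a question of Stone \cite{Stone}, who asked
whether metric spaces are paracompact in the uniform sense. Separable spaces have
the property, but Pelant \cite{Pelant75} and Shchepin \cite{Shchepin} proved that
$\ell_\infty(\Gamma)$ fails it when $\Gamma$ is large enough.

\smallskip

This property governs nonlinear embeddings into the spaces $c_0(\Gamma)$. For a
map $F$ between metric spaces, let
\begin{align*}
\omega_F(t)&=\sup\{d(F(x),F(x')) \mid d(x,x')\le t\},\\
\rho_F(t)&=\inf\{d(F(x),F(x')) \mid d(x,x')\ge t\}.
\end{align*}
The map $F$ is a \textit{uniform embedding} if it is uniformly continuous and
$\rho_F(t)>0$ for all $t>0$. It is a \textit{coarse embedding} if $\omega_F$ is
finite and $\rho_F(t)\to\infty$ as $t\to\infty$. Aharoni \cite{Aharoni} showed
that every separable metric space has a bi-Lipschitz embedding into $c_0$. By
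results of Pelant \cite{Pelant94} and Swift \cite{Swift}, a Banach space has the
uniform Stone property iff it embeds uniformly into some $c_0(\Gamma)$, iff it
embeds coarsely into some $c_0(\Gamma)$.

\smallskip

Swift \cite{Swift} and H\'ajek--Schlumprecht \cite{HS} asked whether
$\ell_\infty$ itself satisfies these conditions. The known obstructions do not
decide this. Pelant--Holick\'y--Kalenda \cite{PHK} proved that $C[0,\omega_1]$
fails them, but Kalton \cite{Kalton11} proved that this space does not embed
uniformly into $\ell_\infty$. The space $\ell_1(\Gamma)$ fails them exactly when
$|\Gamma|\ge\aleph_\omega$ (see Pelant--R\"odl \cite{PR} and
H\'ajek--Johanis--Schlumprecht \cite{HJS}). As $\ell_\infty$ contains
$\ell_1(2^{\aleph_0})$, this gives an answer only if
$2^{\aleph_0}>\aleph_\omega$. We know of no earlier answer in ZFC, though we have
not been able to survey the most recent literature on the question.

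\smallskip

Our first result gives a negative answer, for a much wider class of targets. A
Banach space has \textit{property (C)} if a family of closed convex subsets has a
common point whenever all its countable subfamilies do. This class contains the
spaces $c_0(\Gamma)$ and, more generally, all weakly compactly generated spaces
(see Section \ref{sec:convex}). Throughout, $B$ denotes the closed unit ball of
$\ell_\infty$, and $\osc(F\restriction_E)$ denotes the diameter of $F(E)$.

\begin{thm}\label{thm:C}
Let $Y$ be a Banach space with property (C), let $F\colon B\to Y$ be any map, and
let $\delta,\varepsilon>0$. There is an uncountable set $E\subseteq B$, whose
points are at mutual distance $2$, such that
$$\osc(F\restriction_E)\le 2\omega_F(\delta)+\varepsilon.$$
Consequently, $B$ does not embed uniformly into $Y$, and $\ell_\infty$ does not
embed coarsely into $Y$.
\end{thm}

\noindent For reflexive $Y$, the last sentence follows from a theorem of Kalton
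\cite{Kalton07}, whose obstruction is already present in $c_0$. In view of
Aharoni's theorem, no separable subset of $\ell_\infty$ can serve as an
obstruction in Theorem \ref{thm:C}.

\smallskip

Theorem \ref{thm:C} belongs to the subject of \textit{oscillation stability},
which looks for large sets on which a uniformly continuous map is almost
constant. Gowers \cite{Gowers} proved that such a map from the unit sphere of
$c_0$ to a compact metric space is almost constant on the sphere of an isometric
copy of $c_0$. Bice--de Rancourt--Hubi\v{c}ka--Kone\v{c}n\'y \cite{BRHK} proved
the analogue for $\ell_\infty$ and weak-* Borel maps, and showed that it is false
for arbitrary Lipschitz maps. Our second result needs neither compactness of the
range nor Borelness. In exchange, the copy it produces is separable and affine.

\begin{thm}\label{thm:WCG}
Let $Y$ be a weakly compactly generated Banach space, let $F\colon B\to Y$ be any
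map, and let $\delta,\varepsilon>0$. For every separable Banach space $X$, there
is an affine isometric embedding $T\colon X\to\ell_\infty$ such that
$T(B_X)\subseteq B$ and
$$\osc(F\restriction_{T(B_X)})\le 4\omega_F(\delta)+\varepsilon.$$
In particular, if $F$ is uniformly continuous, this oscillation can be made
arbitrarily small.
\end{thm}

\noindent It follows that the Stone property fails in a strong way.

\begin{cor}\label{cor:Stone}
For every separable Banach space $X$, each point-finite uniform cover of $B$ has
a member containing an affine isometric copy of $B_X$. In particular, neither $B$
nor $\ell_\infty$ has the uniform Stone property.
\end{cor}

The idea behind both proofs comes from \cite{BRHK}. A vector of $\ell_\infty$ is
read as a word over a finite alphabet, whose amplitude changes by steps of size
about $1/n$. Taking each step a little late then changes the vector by only about
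$1/n$. As a result, a small fattening of a combinatorially homogeneous set of
words contains a whole geometric copy. In \cite{BRHK} the homogeneous set is
provided by the Carlson--Simpson theorem \cite{CS}. That theorem is not available
here, because our colourings are arbitrary and have infinitely many colours. We
replace it with two countable pigeonhole principles, one for dominating subsets
of $\N^\N$ and one proved by the fusion method of Prikry--Silver forcing. The
comparison of interlacing sequences through weak limits is due to Kalton
\cite{Kalton07}, and backward inductions along $\omega_1$ are used for similar
purposes in \cite{PHK,Kalton11}. The main difficulty is to make such arguments
work with only countably many coordinates.

\smallskip

Section \ref{sec:convex} recalls the two classes of target spaces and proves one
convexity lemma for each. Theorem \ref{thm:C} is proved in Section \ref{sec:C}.
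Section \ref{sec:WCG} contains the proofs of Theorem \ref{thm:WCG} and Corollary
\ref{cor:Stone}, and ends with two limitations on possible improvements.

\bigskip

\section{Corson's property and weak compactness}\label{sec:convex}

We let $\N=\{0,1,2,\ldots\}$. Banach spaces are real, and $B_X$ and $S_X$ are the
closed unit ball and the unit sphere of $X$. The convex hull of a set $A$ is
written $\conv A$. We use Mazur's theorem that a convex set has the same weak and
norm closures.

\smallskip

A Banach space is \textit{weakly compactly generated} (WCG) if it is the closed
linear span of a weakly compact set. By Krein's theorem, this set can be taken
convex and symmetric, and then the union of its positive integer multiples is
dense. Separable spaces, reflexive spaces and the spaces $c_0(\Gamma)$ are WCG.
Every WCG space is Lindel\"of in its weak topology \cite{Talagrand}, and so has
property (C). The latter property was introduced by Corson \cite{Corson}, and Pol
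\cite{Pol} showed that it is strictly weaker than being weakly Lindel\"of.

\smallskip

For $f,g\in\N^\N$, write $g\le f$ if $g(m)\le f(m)$ for all $m$, and $g\le^* f$
if this holds for all but finitely many $m$. Any countable family
$(g_k)_{k\in\N}$ has a $\le^*$-upper bound, namely
\begin{equation}\label{eq:diag}
g(m)=\max_{k\le m}g_k(m).
\end{equation}
A set $D\subseteq\N^\N$ is \textit{dominating} if for every $g$ there is $f\in D$
with $g\le^* f$. By \eqref{eq:diag}, if a dominating set is split into countably
many pieces, then one of the pieces is dominating.

\smallskip

Our first lemma gives a substitute for a limit along a dominating set. What
matters is that the integer $k$ does not depend on $g$.

\begin{lem}\label{lem:C}
Let $Y$ have property (C), let $D\subseteq\N^\N$ be dominating, let
$(y_f)_{f\in D}$ be vectors of $Y$, and let $\eta>0$. There are $y\in Y$ and
$k\in\N$ such that, for every $g\in\N^\N$,
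$$d\bigl(y,\ \conv\{y_f \mid f\in D \text{ and } f(m)\ge g(m)
\text{ for all } m\ge k\}\bigr)<\eta.$$
\end{lem}

\begin{proof}
Let $C_g$ be the closed convex hull of $\{y_f\mid f\in D,\ g\le^* f\}$. These sets
are nonempty, and by \eqref{eq:diag} any countably many of them have a common
point. Hence there is a vector $y$ belonging to all of them.

Suppose that for each $k$ the inequality fails for some $g_k$, and define $g$ by
\eqref{eq:diag}. As $y\in C_g$, there is a finite set $D'\subseteq D$ such that
$g\le^*f$ for all $f\in D'$ and $d(y,\conv\{y_f\mid f\in D'\})<\eta$. For $k$
large enough, every $f\in D'$ satisfies $f(m)\ge g(m)\ge g_k(m)$ for all
$m\ge k$. This contradicts the choice of $g_k$.
\end{proof}

The second lemma does the same job for a partial order that need not be directed.
Its proof is a variant of the easy half of James' characterization of weak
compactness by separated convex hulls.

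\begin{lem}\label{lem:chain}
Let $K$ be a weakly compact convex subset of a Banach space, let $P$ be a
nonempty partially ordered set, and let $\eta>0$. Suppose that a set
$L(r)\subseteq K$ is given for each $r\in P$, and that every element of $P$ lies
below some $r$ with $L(r)\ne\varnothing$. For $q\in P$, let $H(q)$ be the union of
all the sets $\conv\{y_1,\ldots,y_l\}$, where $y_k\in L(r_k)$ for some chain
$q\le r_1\le\cdots\le r_l$. Then there are $p\in P$ and $y\in K$ such that
$d(y,H(q))<\eta$ for all $q\ge p$.
\end{lem}

\begin{proof}
Note that $H(q)$ shrinks when $q$ increases. If the conclusion fails, then for
all $p\in P$ and $y\in K$ there is $q\ge p$ with $d(y,H(q))\ge\eta$. Given a norm
compact set $C\subseteq K$, we can apply this successively to the points of a
finite $\eta/2$-net of $C$, and find $q\ge p$ with $d(C,H(q))\ge\eta/2$.

We can therefore choose recursively $r_1\le q_1\le r_2\le q_2\le\cdots$ and
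$y_k\in L(r_k)$ such that $C_k=\conv\{y_1,\ldots,y_k\}$ is at distance at least
$\eta/2$ from $H(q_k)$. Observe that $H(q_k)$ contains $\conv\{y_j\mid j>k\}$. Let
$z$ be a weak cluster point of $(y_k)$. By Mazur's theorem, $z$ is in the norm
closure of every $H(q_k)$, and $d(z,C_k)\to0$. This is a contradiction.
\end{proof}

\bigskip

\section{Spaces with property (C)}\label{sec:C}

In this section we prove Theorem \ref{thm:C}. We identify $\ell_\infty$ with
$\ell_\infty(\N\times\N)$ and fix an integer $n\ge1$. A \textit{node of length
$i$}, where $0\le i\le n$, is a sequence $\sigma=(f_1,\ldots,f_i)$ in $\N^\N$ with
$f_1\le\cdots\le f_i$. A node of length $n$ is called a \textit{leaf}. To a leaf
$\sigma$ we associate the vector $x_\sigma\in B$ given by
$$x_\sigma(m,l)=1-\frac2n\,\bigl|\{i\mid f_i(m)\le l\}\bigr|.$$
Thus the $m$-th column of $x_\sigma$ runs down the staircase
$(1,1-\frac2n,\ldots,-1)$, taking its steps at the times $f_1(m),\ldots,f_n(m)$.

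\begin{lem}\label{lem:stairs}
Let $\sigma=(f_1,\ldots,f_n)$ and $\sigma'=(f'_1,\ldots,f'_n)$ be leaves.
\begin{enumerate}
\item If $f'_i\le f_{i+1}$ and $f_i\le f'_{i+1}$ for all $1\le i<n$, then
$\|x_\sigma-x_{\sigma'}\|\le2/n$.
\item If $f_n(m)<f'_1(m)$ for some $m$, then $\|x_\sigma-x_{\sigma'}\|=2$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), $f_{i+1}(m)\le l$ implies $f'_i(m)\le l$, and symmetrically. So the two
cardinalities defining $x_\sigma(m,l)$ and $x_{\sigma'}(m,l)$ differ by at most
$1$. In (2), take $l=f_n(m)$. Then $x_\sigma(m,l)=-1$ and $x_{\sigma'}(m,l)=1$.
\end{proof}

The theorem rests on the following proposition.

\begin{prop}\label{prop:C}
Let $Y$ have property (C), let $F\colon B\to Y$ be any map, and let $\eta>0$.
There is $y\in Y$ such that, for every $g\in\N^\N$, some leaf
$\sigma=(f_1,\ldots,f_n)$ satisfies
$$g\le^*f_1\qquad\text{and}\qquad\|F(x_\sigma)-y\|\le\omega_F(2/n)+n\eta.$$
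\end{prop}

Let us first see why this is enough.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Take $n$ with $2/n\le\delta$, let $\eta=\varepsilon/2n$, and let $y$ be given by
Proposition \ref{prop:C}. By \eqref{eq:diag}, we can choose recursively leaves
$\sigma^\alpha=(f_1^\alpha,\ldots,f_n^\alpha)$, for $\alpha<\omega_1$, such that
$\|F(x_{\sigma^\alpha})-y\|\le\omega_F(\delta)+\varepsilon/2$ and
$f_n^\beta+1\le^*f_1^\alpha$ whenever $\beta<\alpha$. By Lemma
\ref{lem:stairs}(2), the set $E=\{x_{\sigma^\alpha}\mid\alpha<\omega_1\}$ is as
required.

In particular, $\rho_F(2)\le2\omega_F(\delta)$ for every $\delta>0$, so $F$ is not
a uniform embedding. Given $\Phi\colon\ell_\infty\to Y$ and $R>0$, apply this
inequality to $F(x)=\Phi(Rx)$ and $\delta=1/R$. We get
$\rho_\Phi(2R)\le2\omega_\Phi(1)$ for every $R$, so $\Phi$ is not a coarse
embedding.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:C}]
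By backward induction on the length, we attach to each node $\sigma$ a vector
$y_\sigma\in Y$ and a \textit{label} $\lambda_\sigma$. For each length, only
countably many labels will occur. If $\sigma$ is a leaf, let
$y_\sigma=F(x_\sigma)$ and $\lambda_\sigma=\varnothing$.

Let $\sigma=(f_1,\ldots,f_i)$ with $i<n$. The functions $f$ such that
$\sigma f=(f_1,\ldots,f_i,f)$ is a node form a dominating set. So there is a
dominating set $D_\sigma$ of such functions on which $\lambda_{\sigma f}$ takes a
constant value $\lambda'_\sigma$. Let $y_\sigma$ and $k_\sigma$ be given by Lemma
\ref{lem:C}, applied to $(y_{\sigma f})_{f\in D_\sigma}$ and $\eta$. Define
$$\lambda_\sigma=\bigl(k_\sigma,\ (f_j(m))_{1\le j\le i,\ m<k_\sigma},\
\lambda'_\sigma\bigr).$$
This ranges over a countable set, so the induction can continue.

\smallskip

Declare the empty node to be \textit{good}, and declare $\sigma f$ to be good when
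$\sigma$ is good and $f\in D_\sigma$. The label of a good node determines the
labels of its good successors. Hence, by induction on $i$, all good nodes of
length $i$ have the same label. For $i<n$, they therefore have the same integer
$k_\sigma=k_i$, and
\begin{equation}\label{eq:stem}
f_i(m)=f'_i(m)\quad\text{for all }m<k_i,
\end{equation}
whenever $i\ge1$ and $(f_1,\ldots,f_i)$ and $(f'_1,\ldots,f'_i)$ are good.

\smallskip

We show that $y=y_\varnothing$ works. Fix $g\in\N^\N$. We build nonempty finite
sets $N_i$ of good nodes of length $i$, starting from $N_0=\{\varnothing\}$ and
$g_0=g$. Suppose that $N_i$ and $g_i$ are defined, with $i<n$. For each
$\sigma\in N_i$, the choice of $y_\sigma$ and $k_\sigma$ provides a nonempty finite
set $D'_\sigma\subseteq D_\sigma$ such that
\begin{gather}
f(m)\ge g_i(m)\quad\text{for all }f\in D'_\sigma\text{ and }m\ge k_i,
\label{eq:tail}\\
d\bigl(y_\sigma,\conv\{y_{\sigma f}\mid f\in D'_\sigma\}\bigr)<\eta.
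\label{eq:mean}
\end{gather}
Let $N_{i+1}=\{\sigma f\mid\sigma\in N_i,\ f\in D'_\sigma\}$, and let $g_{i+1}$ be
the pointwise maximum of the last entries of the nodes in $N_{i+1}$.

\begin{claim}\label{claim:close}
For all $\sigma,\sigma'\in N_n$, we have $\|x_\sigma-x_{\sigma'}\|\le2/n$.
\end{claim}

\begin{proof}
Write $\sigma=(f_1,\ldots,f_n)$ and $\sigma'=(f'_1,\ldots,f'_n)$, and let
$1\le i<n$. If $m\ge k_i$, then $f'_i(m)\le g_i(m)\le f_{i+1}(m)$ by
\eqref{eq:tail}. If $m<k_i$, then $f'_i(m)=f_i(m)\le f_{i+1}(m)$ by
\eqref{eq:stem}. So $f'_i\le f_{i+1}$, and by symmetry $f_i\le f'_{i+1}$. Now
apply Lemma \ref{lem:stairs}(1).
\end{proof}

Using \eqref{eq:mean} once at each length, we find
$z\in\conv\{F(x_{\sigma'})\mid\sigma'\in N_n\}$ with $\|y-z\|\le n\eta$. Take any
$\sigma=(f_1,\ldots,f_n)\in N_n$. By Claim \ref{claim:close} and the convexity of
balls, $\|F(x_\sigma)-z\|\le\omega_F(2/n)$. Finally, $g\le^*f_1$ by
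\eqref{eq:tail}.
\end{proof}

\bigskip

\section{Weakly compactly generated spaces}\label{sec:WCG}

To find a copy of $B_X$ we need more vectors than the staircases of Section
\ref{sec:C}. We will use words whose letters are arbitrary, and whose
\textit{amplitude} runs down a staircase. We return to $\N$ as the set of
coordinates, and call its elements \textit{places}.

\smallskip

Fix $n\ge1$. For $0\le i\le n$, let
$\Sigma_i=\{j/n\mid j\in\mathbb Z,\ |j|\le i\}$. For $1\le i\le n$, fix a map
$h_i\colon[-\frac in,\frac in]\to\Sigma_{i-1}$ such that
\begin{equation}\label{eq:round}
|h_i(a)-a|\le1/n\quad\text{for all }a.
\end{equation}
A \textit{partial word} is a function $p$ from a subset of $\N$ to $\Sigma_n$ whose
set of \textit{free places} $\fr(p)=\N\setminus\dom(p)$ is infinite. We write
$\bar p\in B$ for the vector obtained by filling the free places with zeros. For
partial words $p$ and $q$, we write $p\le_i q$, and call $q$ an
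\textit{$i$-extension} of $p$, if $q$ extends $p$ and all the new letters belong to
$\Sigma_i$. This is a partial order, and $p\le_{i-1}q$ implies $p\le_iq$.

\begin{defin}
Let $G\subseteq B$ and let $p$ be a partial word. The set $G$ is \textit{$0$-large
at $p$} if $\bar p\in G$. For $1\le i\le n$, it is \textit{$i$-large at $p$} if for
every $q\ge_ip$ there is $r\ge_iq$ such that $G$ is $(i-1)$-large at $r$. It is
\textit{large} if it is $n$-large at some partial word.
\end{defin}

\noindent If $G$ is $i$-large at $p$, then so is every superset of $G$. Moreover,
$G$ is then $i$-large at every $i$-extension of $p$. For $i=0$, this holds because
$\Sigma_0=\{0\}$.

\smallskip

We will prove three things about large sets: they satisfy a countable pigeonhole
principle, their fattenings contain balls, and $F$ is almost constant on one of
them.

\begin{prop}\label{prop:pigeon}
If $B=\bigcup_{j\in\N}G_j$, then some $G_j$ is large.
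\end{prop}

\begin{proof}
We show by induction on $i$ that for every partial word $p$ there are $q\ge_ip$
and $j$ such that $G_j$ is $i$-large at $q$. This is clear for $i=0$. Let
$i\ge1$, and suppose that the statement holds for $i-1$ but fails for $i$ and $p$.
Call a partial word \textit{$j$-bad} if $G_j$ is $(i-1)$-large at none of its
$i$-extensions. An $i$-extension of a $j$-bad word is $j$-bad. By our assumption,
every $q\ge_ip$ has a $j$-bad $i$-extension, for every $j$.

We build partial words $p=p_0\le_ip_1\le_i\cdots$ and distinct places
$t_0,t_1,\ldots$ such that $R_j=\{t_0,\ldots,t_j\}$ is contained in $\fr(p_{j+1})$,
and $p_{j+1}\cup s$ is $j$-bad for every $s\colon R_j\to\Sigma_i$. Given $p_j$,
choose a new place $t_j\in\fr(p_j)$. Starting from $q=p_j$, go through the
finitely many maps $s\colon R_j\to\Sigma_i$. For each of them, take a $j$-bad
$i$-extension of $q\cup s$, erase its letters on $R_j$, and call the result $q$.
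The last $q$ is a suitable $p_{j+1}$.

The union $p_\infty$ of the $p_j$ is a partial word, since it leaves every $t_j$
free. By the induction hypothesis, there are $r\ge_{i-1}p_\infty$ and $j$ such
that $G_j$ is $(i-1)$-large at $r$. After writing zeros at the places of $R_j$ that
are still free, we may assume that $R_j\subseteq\dom(r)$. But then $r$ is an
$i$-extension of the $j$-bad word $p_{j+1}\cup(r\restriction_{R_j})$, a
contradiction.
\end{proof}

\begin{prop}\label{prop:ball}
Let $G\subseteq B$ be large and let $X$ be a separable Banach space. There is an
affine isometric embedding $T\colon X\to\ell_\infty$ such that
$T(B_X)\subseteq B$, and every point of $T(B_X)$ is within $2/n$ of some point of
$G$.
\end{prop}

The coordinates of $T$ will be given by linear functionals. We choose them in $n$
rounds, and in each round we serve the vectors of a dense sequence one after the
other. The letters written for one vector are seen by all the others. Those
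already served have moved one step down the staircase, but by \eqref{eq:round}
they can still copy what they see up to $1/n$. The next lemma makes this precise.

\begin{lem}\label{lem:rounds}
Let $Z$ be a Banach space, $G\subseteq B$, $0\le i\le n$, and let $A\subseteq\N$
be infinite. For each $j\in\N$, let $e_j\in S_Z$, and let $p_j$ be a partial word
such that $G$ is $i$-large at $p_j$ and $\fr(p_j)$ is a cofinite subset of $A$.
Then there are functionals $\gamma_t\in Z^*$, $t\in A$, of norm at most $i/n$, and
vectors $x_j\in G$ extending $p_j$, such that
$$|x_j(t)-\gamma_t(e_j)|\le1/n\quad\text{for all }j\in\N\text{ and }
t\in\fr(p_j).$$
\end{lem}

\begin{proof}
We argue by induction on $i$. For $i=0$, take $\gamma_t=0$ and $x_j=\bar p_j$. Let
$i\ge1$, and choose $e_j^*\in S_{Z^*}$ with $e_j^*(e_j)=1$. We first define some of
the $\gamma_t$, in stages. A place $t\in A$ is \textit{vacant} as long as
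$\gamma_t$ is undefined. Some vacant places will be \textit{reserved}, which means
that they stay vacant during all the stages. At each moment, infinitely many
places will be vacant and finitely many will be reserved.

\smallskip

At stage $j$, reserve one new vacant place, as well as all vacant places of the
finite set $A\setminus\fr(p_j)$. Let $R_j$ be the set of reserved places that lie
in $\fr(p_j)$. Then treat the finitely many maps $s\colon R_j\to\Sigma_{i-1}$ in
turn, as follows. Extend $p_j\cup s$ by writing $h_i(\gamma_t(e_j))$ at each place
$t\in\fr(p_j)$ that is not vacant. The result is a partial word $q\ge_ip_j$, whose
free places are exactly the vacant unreserved places. Choose $r_{j,s}\ge_iq$ at
which $G$ is $(i-1)$-large, and set
$$\gamma_t=r_{j,s}(t)\,e_j^*\qquad\text{for }t\in\dom(r_{j,s})\setminus\dom(q).$$
These functionals have norm at most $i/n$. The vacant unreserved places now form
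the infinite set $\fr(r_{j,s})$, so the construction can go on.

\smallskip

Let $A'$ be the set of places that are still vacant after all stages. It is
infinite, as it contains the reserved places. Extend $r_{j,s}$ to $p_{j,s}$ by
writing $h_i(\gamma_t(e_j))$ at each $t\in\fr(r_{j,s})\setminus A'$. Then
$\fr(p_{j,s})$ is $A'$ minus the finitely many places reserved up to stage $j$.
Since $r_{j,s}\le_{i-1}p_{j,s}$, the set $G$ is $(i-1)$-large at $p_{j,s}$. Apply
the induction hypothesis to $A'$ and the countably many pairs $(e_j,p_{j,s})$. It
defines $\gamma_t$ for $t\in A'$, and gives vectors $x_{j,s}\in G$ extending
$p_{j,s}$.

Given $j$, define $s\colon R_j\to\Sigma_{i-1}$ by $s(t)=h_i(\gamma_t(e_j))$, and
let $x_j=x_{j,s}$. Let $t\in\fr(p_j)$. If $t\in\dom(p_{j,s})$, then $x_j(t)$ is
equal to $\gamma_t(e_j)$ or to $h_i(\gamma_t(e_j))$, and the required inequality
follows from \eqref{eq:round}. Otherwise, it is given by the induction hypothesis.
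\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ball}]
Let $Z=X\oplus_\infty\R$, and let $(e_j)$ be a dense sequence in $S_Z$. Let $G$ be
$n$-large at $p$, and split $\fr(p)$ into two infinite sets $A$ and $A_1$. Choose
$(\gamma_t)_{t\in A_1}$ in $B_{Z^*}$ such that
$\|e\|=\sup_{t\in A_1}|\gamma_t(e)|$ for all $e\in Z$. Extend $p$ to $p_j$ by
writing $h_n(\gamma_t(e_j))$ at each $t\in A_1$. Then $\fr(p_j)=A$, and $G$ is
$n$-large at $p_j$. Lemma \ref{lem:rounds} with $i=n$ provides functionals
$(\gamma_t)_{t\in A}$ in $B_{Z^*}$ and vectors $x_j\in G$.

Define $U\colon Z\to\ell_\infty$ by $U(e)(t)=p(t)$ for $t\in\dom(p)$, and
$U(e)(t)=\gamma_t(e)$ for $t\in\fr(p)$. This is an affine isometric embedding with
$U(B_Z)\subseteq B$, and $\|U(e_j)-x_j\|\le1/n$ for all $j$. By density, every
point of $U(S_Z)$ is within $2/n$ of some $x_j$. Since
$B_X\times\{1\}\subseteq S_Z$, we can take $T(v)=U(v,1)$.
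\end{proof}

\begin{prop}\label{prop:conc}
Let $Y$ be a WCG space, let $F\colon B\to Y$ be any map, and let $\eta>0$. There is
$y\in Y$ such that the set
$$\{x\in B\mid\|F(x)-y\|\le\omega_F(1/n)+(n+1)\eta\}$$
is large.
\end{prop}

\begin{proof}
There are countably many weakly compact convex sets whose union is dense in $Y$.
By Proposition \ref{prop:pigeon}, for one of them, say $K$, the set
$G=\{x\in B\mid d(F(x),K)<\eta\}$ is large.

For $0\le i\le n$ and each partial word $p$, we define a set $L_i(p)\subseteq K$.
Let $L_0(p)$ consist of those $y\in K$ with $\|y-F(\bar p)\|<\eta$. For $i\ge1$,
let $L_i(p)$ consist of those $y\in K$ with the following property: for every
$q\ge_ip$, there are a chain $q\le_ir_1\le_i\cdots\le_ir_l$ and vectors
$y_k\in L_{i-1}(r_k)$ such that $d(y,\conv\{y_1,\ldots,y_l\})<\eta$. Observe that
\begin{equation}\label{eq:persist}
p\le_iq\quad\Longrightarrow\quad L_i(p)\subseteq L_i(q).
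\end{equation}

\begin{claim}\label{claim:exist}
If $G$ is $i$-large at $p$, then $L_i(p')\ne\varnothing$ for some $p'\ge_ip$.
\end{claim}

\begin{proof}
For $i=0$, take $p'=p$. For $i\ge1$, let $P$ be the set of $i$-extensions of $p$,
ordered by $\le_i$. By largeness and the claim for $i-1$, every element of $P$
lies below some $r\in P$ with $L_{i-1}(r)\ne\varnothing$. Now apply Lemma
\ref{lem:chain} with $L=L_{i-1}$.
\end{proof}

For $y\in Y$, write
$G_i(y)=\{x\in B\mid\|F(x)-y\|\le\omega_F(1/n)+(i+1)\eta\}$. The point of the next
claim is that the term $\omega_F(1/n)$ appears only once. This is because the
rounding errors of different rounds occur at different places.

\begin{claim}\label{claim:conc}
Let $p,p_1,\ldots,p_l$ be partial words with the same domain, such that
$\|\bar p-\bar p_k\|\le1/n$ for all $k$. Let $y_k\in L_i(p_k)$ for all $k$, and let
$y\in\conv\{y_1,\ldots,y_l\}$. Then $G_i(y)$ is $i$-large at $p$.
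\end{claim}

\begin{proof}
If $i=0$, then $\|F(\bar p)-y_k\|\le\omega_F(1/n)+\eta$ for all $k$, so
$\bar p\in G_0(y)$. Let $i\ge1$, and assume the claim for $i-1$. Let $q\ge_ip$, and
write $q=p\cup w_0$, where $w_0$ is a $\Sigma_i$-valued function on a subset of
$\fr(p)$.

For $k=1,\ldots,l$ in turn, apply the definition of $y_k\in L_i(p_k)$ to the
$i$-extension $p_k\cup w$, where $w$ is the last function constructed so far. This
produces $\Sigma_i$-valued functions $w_0\subseteq w_1\subseteq\cdots\subseteq w_N$
on subsets of $\fr(p)$, indices $k(\nu)$, and vectors
$$z_\nu\in L_{i-1}(p_{k(\nu)}\cup w_\nu)\qquad(1\le\nu\le N),$$
such that each $y_k$ is within $\eta$ of $\conv\{z_1,\ldots,z_N\}$. Hence
$\|y-z\|\le\eta$ for some $z\in\conv\{z_1,\ldots,z_N\}$.

Let $r=p\cup w_N$, which is an $i$-extension of $q$. Extend $p_{k(\nu)}\cup w_\nu$
to $r_\nu$ by writing $h_i(w_N(t))$ at each $t\in\dom(w_N)\setminus\dom(w_\nu)$. By
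\eqref{eq:persist}, we have $z_\nu\in L_{i-1}(r_\nu)$. The words $r$ and $r_\nu$
have the same domain. They differ by at most $1/n$ on $\dom(p)$ by assumption, they
agree on $\dom(w_\nu)$, and they differ by at most $1/n$ on the rest of their
domain by \eqref{eq:round}. By the induction hypothesis, $G_{i-1}(z)$ is
$(i-1)$-large at $r$. So is its superset $G_i(y)$, as required.
\end{proof}

By Claim \ref{claim:exist}, there are a partial word $p$ and a vector
$y\in L_n(p)$. By Claim \ref{claim:conc}, applied with $l=1$ and $p_1=p$, the set
$G_n(y)$ is $n$-large at $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:WCG}]
Take $n$ with $2/n\le\delta$, and let $\eta=\varepsilon/(2n+2)$. By Proposition
\ref{prop:conc}, there are $y\in Y$ and a large set $G$ such that
$\|F(x)-y\|\le\omega_F(\delta)+\varepsilon/2$ for all $x\in G$. Let $T$ be given by
Proposition \ref{prop:ball}. Every $x\in T(B_X)$ is within $\delta$ of a point of
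$G$, and so satisfies $\|F(x)-y\|\le2\omega_F(\delta)+\varepsilon/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Stone}]
Let $\mathcal U$ be a point-finite cover of $B$ such that each open ball of radius
$r$ of the metric space $B$ lies in a member of $\mathcal U$. For $x\in B$ and
$U\in\mathcal U$, let
$$F(x)(U)=\min\{r,\ d(x,B\setminus U)\},$$
where $d(x,\varnothing)=\infty$. By point-finiteness, $F$ takes its values in the
WCG space $c_0(\mathcal U)$, and it is $1$-Lipschitz. Theorem \ref{thm:WCG} gives
$T$ with $\osc(F\restriction_{T(B_X)})<r$. Choose $U\in\mathcal U$ with
$F(T(0))(U)=r$. Then $F(x)(U)>0$ for all $x\in T(B_X)$, so $T(B_X)\subseteq U$.

Taking $X=\R$, we see that $\mathcal U$ has a member of diameter $2$. So the cover
of $B$ by its open balls of radius $1/2$ has no point-finite uniform refinement.
The same is true in $\ell_\infty$, since such a refinement could be restricted
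to $B$.
\end{proof}

We finish with two limitations. The first shows that affine copies cannot be
replaced with linear ones, even if one only asks for small oscillation on a
sphere. The second, which is well known, shows that ZFC cannot prove Corollary
\ref{cor:Stone} for point-countable covers.

\begin{prop}\label{prop:sharp}
\leavevmode
\begin{enumerate}
\item There is a $2$-Lipschitz map $F\colon S_{\ell_\infty}\to c_0$ such that
$\|F(x)-F(-x)\|\ge1/2$ for all $x\in S_{\ell_\infty}$.
\item Under the continuum hypothesis, every uniform cover of $\ell_\infty$ has a
uniform refinement in which each point belongs to only countably many members.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $F(x)(m)=x(m)\bigl(1-\max_{l<m}|x(l)|\bigr)$, where the empty maximum is
$0$. Since $\|x\|=1$, we have $F(x)\in c_0$. The map $F$ is odd and $2$-Lipschitz.
At the first $m$ with $|x(m)|\ge1/2$, we have $|F(x)(m)|\ge1/4$.

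(2) Write $O(z,r)$ for an open ball, and suppose that every ball $O(z,3r)$ lies in
a member of the given cover. Enumerate $\ell_\infty$ as
$(z_\alpha)_{\alpha<\omega_1}$, and let
$$V_\alpha=O(z_\alpha,3r)\setminus\bigcup_{\beta<\alpha}O(z_\beta,r).$$
The point $z_\beta$ belongs to no $V_\alpha$ with $\alpha>\beta$. Given $x$, let
$\alpha$ be least with $\|x-z_\alpha\|<2r$. Then $O(x,r)\subseteq V_\alpha$, so the
$V_\alpha$ form a uniform refinement.
\end{proof}

\bigskip

\end{document}
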